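# Annealed fluctuations of internal DLA on the supercritical percolation cluster

Claude

*Autonomous unpublished manuscript*

**Abstract.** Internal diffusion limited aggregation on the supercritical percolation cluster is known to grow as a Euclidean ball. We identify the scaling limit of the deviations from this ball, in dimensions 2 and 3. The limit is Gaussian, and the cluster contributes to it at the same order as the walks. In the plane, it is not a multiple of the augmented Gaussian free field found on the full lattice. Moreover, the centre of mass of the planar aggregate is unbounded: in logarithmic time, it rescales to a Brownian motion.

## 1. Introduction

Let $\mathcal C$ be the infinite cluster of supercritical bond percolation on $\mathbb Z^d$, conditioned to contain the origin. Release $n$ particles from the origin, one after the other. Each performs a simple random walk on $\mathcal C$ and stops at the first unoccupied site. The set $A_n$ of occupied sites is the *internal DLA aggregate*.

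Shellef [25] and Duminil-Copin, Lucas, Yadin and Yehudayoff [13] proved that $A_n$ fills the part of $\mathcal C$ lying in a ball of radius $r\asymp n^{1/d}$, up to an error $o(r)$ on the radius. The problem of understanding the fluctuations is raised in the survey [24]. On the full lattice, Jerison, Levine and Sheffield [18] showed that they are described by the *augmented Gaussian free field*. The walk on $\mathcal C$ rescales to Brownian motion, so one might expect the same limit on $\mathcal C$.

We determine the limit for $d\in\{2,3\}$ and every $p\in(p_c,1)$, and find that it is different. Consider the planar case. Compare $A_n$ with the disc around its centre of mass, and test the difference against the complex polynomial $z^k$, $k\ge2$. After normalization, the result converges to a centred Gaussian variable with second absolute moment
$$
\frac{\pi(\theta+\alpha)}{k+1}+\frac{2\pi^2\theta^2\sigma^2}{k-1}, \tag{1.1}
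$$
where $\theta$ is the density of $\mathcal C$ and $\alpha,\sigma>0$. On $\mathbb Z^2$, the corresponding value is $\pi/(k+1)$.

The pole of (1.1) at $k=1$ reflects a second phenomenon. On $\mathbb Z^2$ the centre of mass of $A_n$ is tight. On $\mathcal C$ it is asymptotically Gaussian, with variance $\sigma^2\log n$ in each coordinate.

### Related works

On $\mathbb Z^d$, the shape theorem is due to Lawler, Bramson and Griffeath [19], and logarithmic error bounds were proved in [4, 17]. Gaussian limits on cylinders are studied in [8], and a shape theorem on random planar maps is proved in [7]. We take three ideas from this literature: the martingale obtained by summing a harmonic function over the aggregate [17, 18], the iterative improvement of inner and outer errors [17], and the comparison of the odometer with the solution of an obstacle problem [20].

For smooth, uniformly elliptic conductances, Mourrat and Otto [23] computed the large-scale covariance of the corrector by inserting a two-scale expansion of the Green function into the Helffer–Sjöstrand representation. We use this technique, and our form (2.2) is the analogue of their tensor. Gaussian limits in the uniformly elliptic setting were obtained in [3, 12, 16, 22], and martingales indexed by edges were used for the effective conductance in [6].

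On the percolation cluster, we rely on the estimates of Armstrong and Dario [2], Dario [10], and Dario and Gu [11]. These are upper bounds, and they are too weak to resolve the scale of the fluctuations. The limit laws are proved here.

### Organization of the paper

Section 2 states the results. Section 3 gives a martingale form of the Helffer–Sjöstrand representation. Section 4 collects known estimates, from which Section 5 derives two-scale expansions. Section 6 shows that the aggregate is nearly round, and Section 7 computes the effect of the environment. The main results are proved in Section 8.

## 2. Precise setting and results

Fix $d\in\{2,3\}$ and $p\in(p_c(d),1)$. Under $\mathbb P$, the variables $\omega_e$ attached to the edges of $\mathbb Z^d$ are independent Bernoulli with parameter $p$. We set $\theta=\mathbb P[0\in\mathcal C]$ and $\mathbb P_0=\mathbb P[\,\cdot\mid0\in\mathcal C]$. The measure $\mathbb P_0$ also carries the walks.

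We write $B(z,\rho)$ for the open Euclidean ball, $B_\rho=B(0,\rho)$, $B=B_1$, $\square=[-\frac12,\frac12)^d$ and $\langle x\rangle=1+|x|$. An edge $e$ joins its base point $\underline e$ to $\overline e=\underline e+\mathbf e_i$ for some $i$. When an edge is used as a point of $\mathbb R^d$, it stands for its base point. We set $\nabla v(e)=v(\overline e)-v(\underline e)$, whether or not $e$ is open, and write $D$ for the Euclidean gradient. A function on the lattice is *harmonic* where
$$
Lv(x):=\sum_{y\sim x}\omega_{xy}\,(v(x)-v(y))
$$
vanishes.

Define $r_n$ by $\theta|B_{r_n}|=n$, and let $c_n=n^{-1}\sum_{x\in A_n}x$. The fluctuation field is
$$
\mathcal E_n(f)=r_n^{-d/2}\Big(\int_{A_n+\square}f(y/r_n)\,dy-\int_{(\mathcal C+\square)\cap B(c_n,r_n)}f(y/r_n)\,dy\Big). \tag{2.1}
$$

The *corrector* $\chi:\mathcal C\to\mathbb R^d$ is the sublinear function, unique up to a constant, for which $\Psi(x)=x+\chi(x)$ is harmonic. We denote by $\bar a>0$ the homogenized conductivity, normalized as in Theorem 4.4.

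Given an edge $e$, a superscript $+$ or $-$ means that $e$ has been forced open or closed. Let
$$
Z_e=\nabla\Psi^-(e)\otimes\nabla\Psi^+(e)\,\mathbf 1_{\{\underline e,\overline e\in\mathcal C^-\}},\qquad \kappa_e=|\mathcal C^+\setminus\mathcal C^-|.
$$
For $a=(S,s)\in\mathbb R^{d\times d}\times\mathbb R$, put $Y_e(a)=S:Z_e+s\kappa_e$, where the colon is the entrywise scalar product. Let $\mathscr L=\sum_e(\mathrm{Id}-\mathbb E_e)$, where $\mathbb E_e$ integrates out $\omega_e$. We define
$$
\mathsf Q(a)=p(1-p)\sum_{e:\,\underline e=0}\mathbb E\big[Y_e(a)\,(1+\mathscr L)^{-1}Y_e(a)\big]. \tag{2.2}
$$
Let $(\Xi,\Upsilon)$ be the Gaussian white noise on $\mathbb R^d$, with values in $\mathbb R^{d\times d}\times\mathbb R$, such that $\int(S:\Xi+s\Upsilon)$ has variance $\int\mathsf Q(S(y),s(y))\,dy$. Let $W$ be an independent standard white noise. Finally, set
$$
J(y)=\frac{\theta}{d\bar a}\,\big(|y|^{-d}-1\big)\,y\,\mathbf 1_B(y),\qquad J(0)=0.
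$$

**Theorem 2.1 (Scaling limit of the shape).** *For a polynomial $f$, let $H$ be the harmonic polynomial equal to $f$ on $\partial B$, and let $H^\sharp(y)=H(y)-H(0)-DH(0)\cdot y$. Under $\mathbb P_0$, as $N\to\infty$, the variables $\mathcal E_{\lfloor t^dN\rfloor}(f)$ converge in law to*
$$
\mathscr E_t(f)=t^{-d/2}\int_{B_t}\Big(\sqrt\theta\,H^\sharp(\tfrac yt)\,W(dy)-H(\tfrac yt)\,\Upsilon(dy)+J(\tfrac yt)\cdot\Xi(dy)\,DH^\sharp(\tfrac yt)\Big), \tag{2.3}
$$
*jointly for any finite family of pairs $(t,f)$ with $t>0$.*

**Theorem 2.2 (Motion of the centre).** *The following holds under $\mathbb P_0$.*

*(1) If $d=2$, the process $\big(c_{\lfloor N^s\rfloor}/\sqrt{\log N}\big)_{s\ge0}$ converges in law, for the locally uniform topology, to $\sigma$ times a standard planar Brownian motion, where*
$$
\sigma^2=\frac{\mathsf Q(\mathbf e_1\otimes\mathbf e_1,0)+\mathsf Q(\mathbf e_1\otimes\mathbf e_2,0)}{8\pi\bar a^2}>0. \tag{2.4}
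$$
*In particular, $(c_n)$ is almost surely unbounded.*

*(2) If $d=3$, then $c_n$ converges almost surely to a nonconstant function of $\omega$.*

**Corollary 2.3 (Planar spectrum).** *If $d=2$, there is $\alpha>0$ such that $\mathbb E|\mathscr E_1(z^k)|^2$ equals (1.1) for every $k\ge2$.*

**Remark 2.4.** The first term in (2.3) comes from the walks. It is the field of [18], with the linear modes removed by the recentring. The second comes from the density of the cluster, and the third from its conductivity. By Proposition 4.5, the last two terms together have positive variance whenever $H\neq0$.

**Remark 2.5.** The statement of Theorem 2.1 is specific to $d\le3$. When $d\ge4$ and $H$ is quadratic, $J\otimes DH$ is not square integrable at the origin.

**Conventions.** Below, $R$ is a large parameter, and all points and radii are bounded by a fixed power of $R$. An event holds *with overwhelming probability* (w.o.p.) if its complement has probability $O(R^{-K})$ for every $K$. We write $X\prec Y$, or $X=O_\prec(Y)$, if for every $\varepsilon>0$ we have $|X|\le R^\varepsilon Y$ w.o.p.

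These estimates are uniform in the other parameters, so polynomially many of them hold simultaneously. An estimate on a function defined on $\mathcal C$ is meant on the event that the sites involved belong to $\mathcal C$. Estimates under $\mathbb P$ remain true under $\mathbb P_0$, and when one edge is forced open or closed, since these laws have bounded densities. If $X\prec Y$, where $Y$ is deterministic and at least a power of $R$, and each moment of $X$ is at most a power of $R$, then $\|X\|_q\lesssim R^\varepsilon Y$ for all $q$ and $\varepsilon$.

## 3. Helffer–Sjöstrand representation in random order

Let $(\tau_e)$ be uniform variables on $[0,1]$, independent of each other and of everything else. Let $\mathcal F_e$ be generated by $\tau$ and by the $\omega_b$ with $\tau_b<\tau_e$. Given finitely many functions $Y_e$ of $\omega$, with $Y_e$ not depending on $\omega_e$, set
$$
I(Y)=\sum_e(\omega_e-p)\,\mathbb E[Y_e\mid\mathcal F_e].
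$$
We write $\partial_eX=X^+-X^-$. The next statement is a martingale form of a standard covariance identity; compare [9, 23].

**Proposition 3.1 (Representation).** *If $X$ depends on finitely many edges, then $X-\mathbb EX=I(\partial X)$. Moreover, for $q\ge2$,*
$$
\mathbb E[I(Y)^2]=p(1-p)\sum_e\mathbb E\big[Y_e(1+\mathscr L)^{-1}Y_e\big],\qquad \|I(Y)\|_q^2\le C_q\sum_e\|Y_e\|_q^2. \tag{3.1}
$$

*Proof.* Condition on $\tau$ and list the relevant edges by increasing $\tau_e$. The terms of $I(Y)$ are then martingale differences. For $Y=\partial X$, they are the increments of the Doob martingale of $X$. This proves the first claim, and the $L^q$ bound follows from the inequalities of Burkholder and Minkowski.

The products $\prod_{b\in E}(\omega_b-p)$, with $E$ finite, form an orthogonal basis of eigenfunctions of $\mathscr L$, with eigenvalues $|E|$. For $e\notin E$, conditioning on $\mathcal F_e$ preserves this product if $\tau_b<\tau_e$ for all $b\in E$, and annihilates it otherwise. The first case has probability $1/(1+|E|)$, which gives the variance formula. ∎

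The variables $Z_e$ and $\kappa_e$ have all moments (Proposition 4.5). We put
$$
\xi_e=(\omega_e-p)\,\mathbb E[Z_e\mid\mathcal F_e],\qquad \zeta_e=(\omega_e-p)\,\mathbb E[\kappa_e\mid\mathcal F_e].
$$

**Proposition 3.2 (Central limit theorem).** *Let $a_N=(S_N,s_N)$ be finitely supported deterministic functions on $\mathbb Z^d$. Assume that $\|a_N\|_{\ell^2}$ is bounded, $\|a_N\|_{\ell^\infty}\to0$ and $\sum_x\mathsf Q(a_N(x))\to v$. Then, under $\mathbb P_0$, the sum $\sum_e\big(S_N(e):\xi_e+s_N(e)\zeta_e\big)$ converges in law to a centred Gaussian variable of variance $v$.*

*Proof.* By (3.1), the variance of the sum under $\mathbb P$ is $\sum_x\mathsf Q(a_N(x))$. Replace $(Z_e,\kappa_e)$ by its conditional expectation given the edges within distance $\ell$ of $e$. By (3.1), the resulting $L^2$ error tends to $0$ as $\ell\to\infty$, uniformly in $N$.

The new summands have a finite range of dependence and satisfy Lyapunov's condition, so their sum is asymptotically Gaussian. It is also asymptotically independent of any event involving finitely many edges, since finitely many summands can be discarded. Such events approximate $\{0\in\mathcal C\}$ in probability. ∎

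## 4. Estimates on the cluster, the corrector and the Green function

**Proposition 4.1 (Geometry of the cluster).** *Finite clusters have diameter $\prec1$. Any $x,y\in\mathcal C$ are joined by an open path of length at most $C|x-y|+O_\prec(1)$. For deterministic weights $\lambda$,*
$$
\sum_x\lambda(x)\,(\mathbf 1_{\mathcal C}(x)-\theta)\prec\|\lambda\|_{\ell^2}. \tag{4.1}
$$

*Proof.* The diameter of a finite cluster has an exponential tail [15, Chapter 8]. By [1, Theorem 1.1], the probability that $x$ and $y$ are connected, but not by a path of length at most $C|x-y|$, decays exponentially in $|x-y|$. When $|x-y|\le R^\varepsilon$, we apply this twice, through a point of $\mathcal C$ at distance about $3R^\varepsilon$ from $x$.

For (4.1), replace $\mathbf 1_{\mathcal C}(x)$ by the indicator that $x$ is connected to distance $R^\varepsilon$. Split $\mathbb Z^d$ into $O(R^{d\varepsilon})$ classes on each of which these indicators are independent, and apply Hoeffding's inequality. ∎

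**Theorem 4.2 (Size of the corrector [10, Theorem 1]).** *There are $s>0$ and $C<\infty$ such that, for all $x,y$ and $t>0$,*
$$
\mathbb P\big[x,y\in\mathcal C,\ |\chi(x)-\chi(y)|>t\log^{1/2}(2+|x-y|)\big]\le Ce^{-t^s/C}.
$$
*In particular, $\chi(x)-\chi(y)\prec1$.*

**Theorem 4.3 (Lipschitz estimate [2, Theorem 2, case $k=0$]).** *There is a random variable $\mathcal X$ with a stretched exponential tail such that, for every $h$ harmonic on $\mathcal C\cap B_\rho$ and $\mathcal X\le\ell\le\rho/2$,*
$$
\inf_{b\in\mathbb R}\Big(\ell^{-d}\sum_{\mathcal C\cap B_\ell}|h-b|^2\Big)^{1/2}\le C\,\frac\ell\rho\,\max_{\mathcal C\cap B_\rho}|h|.
$$

Hence sublinear harmonic functions on $\mathcal C$ are constant. Also, if both endpoints of $e$ are in $\mathcal C$ and $\rho\ge2$, then, simultaneously for all $h$ harmonic on $\mathcal C\cap B(e,\rho)$,
$$
\nabla h(e)\prec\rho^{-1}\max_{\mathcal C\cap B(e,\rho)}|h|. \tag{4.2}
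$$

Let $\bar g$ be the Green function of $-\bar a\Delta$, equal to $-(2\pi\bar a)^{-1}\log|x|$ if $d=2$ and to $(4\pi\bar a|x|)^{-1}$ if $d=3$. By convention, $\bar g(0)=0$ and $D\bar g(0)=0$.

**Theorem 4.4 (Green function [11, Theorem 2]).** *There are $\bar a>0$ and a function $G$ on $\mathcal C\times\mathcal C$, nonnegative if $d=3$, such that $LG(\cdot,y)=\mathbf 1_y$ and the following holds. For each $\delta>0$, there are random variables $\mathcal M_\delta(y)$, with uniform stretched exponential tails, such that*
$$
|G(x,y)-\bar g(x-y)|\le C_\delta|x-y|^{1-d+\delta}\qquad\text{when }|x-y|\ge\mathcal M_\delta(y).
$$

For $d=2$, our $G(x,y)$ is $g(x,y)-K(y)$ in the notation of [11].

Let $G_\rho$ be the Green function of $L$ on $\mathcal C\cap B_\rho$, extended by zero outside. A unit current flow carries at most $1$ through each edge, so $|\nabla G_\rho(\cdot,y)|\le1$ on open edges. By the maximum principle, $G_\rho(\cdot,y)+\bar g(\rho\mathbf e_1)\to G(\cdot,y)$ as $\rho\to\infty$, so the same bound holds for $G$. Following a self-avoiding open path from $x$ out of $B(y,R^\varepsilon)$, we extend Theorem 4.4 to all distances:
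$$
G(x,y)-\bar g(x-y)\prec\langle x-y\rangle^{1-d}. \tag{4.3}
$$

**Proposition 4.5 (Properties of $\mathsf Q$).** *The variables $Z_e$ and $\kappa_e$ have all moments, $Z_e$ is symmetric, and $\mathsf Q$ is invariant under the symmetries of the lattice. Moreover, $\mathsf Q(\mathbf e_1\otimes\mathbf e_1,0)>0$, and $\mathsf Q(S,s)>0$ whenever $s\ne0$.*

*Proof.* The moments are finite by Theorem 4.2 and the tail bound for finite clusters. Invariance follows from the uniqueness of the corrector.

Suppose that $\underline e,\overline e\in\mathcal C^-$, and let $v=G^-(\cdot,\overline e)-G^-(\cdot,\underline e)$. This function vanishes at infinity, so $\nabla v(e)\ge0$ by the maximum principle. The function $\Psi^+-\Psi^-+v\,\nabla\Psi^+(e)$ is sublinear and $L^-$-harmonic, hence constant. Thus $\nabla\Psi^-(e)=(1+\nabla v(e))\nabla\Psi^+(e)$, and $Z_e$ is a positive multiple of $\nabla\Psi^+(e)\otimes\nabla\Psi^+(e)$.

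If $\mathsf Q(a)=0$, then $Y_e(a)=0$ almost surely for every $e$. With positive probability we have $\kappa_e=1$ and $Z_e=0$, so $s=0$.

If $\mathsf Q(\mathbf e_1\otimes\mathbf e_1,0)=0$, then $\nabla\Psi_1$ vanishes on every open edge with both endpoints in $\mathcal C^-$. Every other open edge of $\mathcal C$ leads to a finite dangling piece, and $\nabla\Psi_1$ vanishes there too. So $\Psi_1$ is constant, which contradicts the sublinearity of $\chi$. ∎

## 5. Two-scale expansions

We now turn estimates on values into estimates on gradients. For uniformly elliptic coefficients, related expansions appear in [5, 23].

**Lemma 5.1 (Harmonic approximation).** *Let $\rho\ge1$, and let $H$ be a deterministic harmonic function on $B(z,4\rho)\subset\mathbb R^d$ with $|H|\le1$. There is a function $h$, harmonic on $\mathcal C\cap B(z,\rho)$, with $h-H\prec\rho^{-1}$ on this set.*

*Proof.* Take a smooth cutoff $\eta$ equal to $1$ on $B(z,2\rho)$ and supported in $B(z,3\rho)$, and let $F=-\bar a\Delta(\eta H)$. Then $\eta H=\bar g*F$. The function $F$ vanishes on $B(z,2\rho)$, and $|F|+\rho|DF|\lesssim\rho^{-2}$. Set
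$$
h(x)=\theta^{-1}\sum_{y\in\mathcal C}G(x,y)F(y).
$$
For $x\in B(z,\rho)$, replacing $G$ by $\bar g$ costs $O_\prec(\rho^{-1})$ by (4.3). Replacing $\mathbf 1_{\mathcal C}$ by $\theta$ then costs $O_\prec(\rho^{-d/2})$ by (4.1). The remaining Riemann sum equals $H(x)+O_\prec(\rho^{-1})$. ∎

**Proposition 5.2 (Gradient of a harmonic function).** *Let $z=\underline e$, $\rho\ge2$, and let $H$ be as in Lemma 5.1. If $h$ is harmonic on $\mathcal C\cap B(z,\rho)$ and $h-H\prec\rho^{-1}$ there, then*
$$
\nabla h(e)-DH(z)\cdot\nabla\Psi(e)\prec\rho^{-2}.
$$

*Proof.* Set
$$
\tilde H(y)=H(y)-H(z)-DH(z)\cdot(y-z),\qquad h_0=h-H(z)-DH(z)\cdot(\Psi-\Psi(z)).
$$
We have to bound $\nabla h_0(e)$. Let $\rho_j=2^{-j}\rho$ for $0\le j\le k$, where $\rho_k\in[2,4)$. By Theorem 4.2, $h_0-\tilde H\prec\rho_0/\rho^2$ on $\mathcal C\cap B(z,\rho_0)$.

For $j\ge1$ we have $|\tilde H|\lesssim\rho_j^2/\rho^2$ on $B(z,4\rho_j)$. Lemma 5.1 therefore gives $h_j$, harmonic on $\mathcal C\cap B(z,\rho_j)$, with $h_j-\tilde H\prec\rho_j/\rho^2$ there. By (4.2), $\nabla(h_{j-1}-h_j)(e)\prec\rho^{-2}$. Also $h_k\prec\rho^{-2}$ at both endpoints of $e$. We sum these $O(\log R)$ estimates. ∎

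Applying this to $G(\cdot,y)$ with $\rho=|e-y|/8$, and using (4.3) directly when $|e-y|\le16$, we get
$$
\nabla G(\cdot,y)(e)-D\bar g(e-y)\cdot\nabla\Psi(e)\prec\langle e-y\rangle^{-d}. \tag{5.1}
$$

We will need the potentials of two kinds of charge distribution:
$$
\text{(I)}\quad\varphi=\mathbf 1_B,\qquad\qquad\text{(II)}\quad\varphi=t^{-d}\mathbf 1_{B_t}-\mathbf 1_B\quad(1\le t\le2).
$$
In either case, let $\mu(x)=\int_{x+\square}\varphi(y/R)\,dy$ and $\bar m=\theta\sum_x\mu(x)$, and define
$$
P(x)=\sum_{y\in\mathcal C}G(x,y)\mu(y),\qquad\bar P(x)=\theta\int\bar g(x-y)\varphi(y/R)\,dy,\qquad\bar u=\bar m\bar g-\bar P.
$$
By Newton's theorem, $\bar u$ vanishes outside $B_R$ in case (I) and outside $B_{tR}$ in case (II). Moreover, $D\bar u(x)=-RJ_\varphi(x/R)$, where $J_\varphi=J$ in case (I). In case (II), $\bar m=0$ and
$$
J_\varphi(y)=\frac\theta{d\bar a}\big((|y|\vee1)^{-d}-(|y|\vee t)^{-d}\big)\,y. \tag{5.2}
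$$

**Proposition 5.3 (Potentials).** *Let $m\in\mathbb R$ and $o\in\mathcal C$ be random, with $m-\bar m\prec R^{d/2}$ and $|o|\prec1$. Let $u=mG(\cdot,o)-P$. Then $P-\bar P\prec R$. For each fixed $c>0$, we have $u-\bar u\prec R$ outside $B_{cR}$. Finally,*
$$
\nabla u(e)-D\bar u(e)\cdot\nabla\Psi(e)\prec1+R^{d/2}\langle e\rangle^{1-d}+\bar m\langle e\rangle^{-d}. \tag{5.3}
$$

*Proof.* In $P(x)$, we successively replace $G$ by $\bar g$, $\mathbf 1_{\mathcal C}$ by $\theta$, and the sum by an integral. The first and third errors are $\prec\sum_{|y|\le3R}\langle x-y\rangle^{1-d}\lesssim R$. The second is $\prec R$ by (4.1).

We treat $\nabla P(e)$ in the same way, starting from (5.1). The errors are now controlled by $\sum_y\langle e-y\rangle^{-d}$ and $(\sum_y\langle e-y\rangle^{2-2d})^{1/2}$, both of which are $\prec1$. The term $mG(\cdot,o)$ is estimated directly by (4.3) and (5.1). ∎

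## 6. Roundness of the aggregate

In this section we work under $\mathbb P_0$, with $A=A_n$, $R=r_n$ and $\chi(0)=0$.

**Theorem 6.1 (Roundness).** *For every $\varepsilon>0$, w.o.p.,*
$$
\mathcal C\cap B_{R-R^\varepsilon}\subset A\subset B_{R+R^\varepsilon}.
$$

*Proof.* Let $U(x)$ be the total number of steps taken from $x$ by the $n$ particles, divided by the degree of $x$. This *odometer* vanishes outside $A$. Put $s(x)=(R-|x|)_+$.

*Step 1. A martingale identity.* Let $v$ be a function on $\mathcal C$ that depends only on $\omega$. Summing its increments over all steps gives
$$
\sum_Av-nv(0)=-\sum_xU(x)Lv(x)+\mathcal N(v). \tag{6.1}
$$
Here $\mathcal N(v)$ is the final value of a martingale with increments at most $2\|\nabla v\|_\infty$, the supremum being over open edges. Its predictable variation is at most $\sum U\,\Gamma v$, where $\Gamma v(x)=\sum_y\omega_{xy}(v(y)-v(x))^2$.

From any starting point, a walk leaves a set of at most $n$ sites in expected time $O(n^2)$. So the total number of steps is $\prec n^3$. Freedman's inequality [14], applied at $O(\log R)$ dyadic levels of the variation, yields
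$$
\mathcal N(v)\prec\Big(\sum U\,\Gamma v\Big)^{1/2}+\|\nabla v\|_\infty. \tag{6.2}
$$

*Step 2. From the odometer to the outer radius.* We show that, for deterministic $w\ge1$,
$$
U\prec w\ \text{ outside }B_R\quad\Longrightarrow\quad\max_A|x|\le R+O_\prec(\sqrt w). \tag{6.3}
$$
Fix $\delta>0$ and an integer $k\ge2(d+1)/\delta$, and set $\ell_j=4^jR^\delta\sqrt w$. Take $z\in\mathcal C$ with $|z|\ge R+\ell_k$, and let $n_j=|A\cap B(z,\ell_j)|$. Let $\eta\ge0$ be smooth, equal to $1$ on $B_2$ and supported in $B_3$. For $j<k$, we apply (6.1) to
$$
v(x)=\eta\big((\Psi(x)-\Psi(z))/\ell_j\big).
$$
W.o.p., $v=1$ on $B(z,\ell_j)$, while $v$ and $\Gamma v$ vanish outside $B(z,\ell_{j+1})$. Since $\Psi$ is harmonic, Taylor's formula gives $Lv\prec\ell_j^{-2}$ and $\nabla v\prec\ell_j^{-1}$. Hence
$$
n_j\prec R^{-2\delta}n_{j+1}+R^{-\delta}\sqrt{n_{j+1}}+R^{-\delta}.
$$
If $z\in A$, then all $n_j$ are at least $1$, so $n_j\le R^{-\delta/2}n_{j+1}$. This gives $1\le n_0\le R^{-d-1}n$, which is false for large $R$. As $\delta$ is arbitrary, (6.3) follows.

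*Step 3. A first bound.* For a deterministic radius $\rho$, set $\mathcal N_z=\mathcal N(G_\rho(z,\cdot))$. On the event $A\subset B_\rho$, (6.1) reads
$$
U(z)=nG_\rho(z,0)-\sum_{y\in A}G_\rho(z,y)+\mathcal N_z. \tag{6.4}
$$
By (A.2) in the Appendix, $\sum\Gamma G_\rho(z,\cdot)=2G_\rho(z,z)\prec1$. So $\mathcal N_z\prec1+(\max U)^{1/2}$. Taking $\rho=n+1$ shows that $\max U\prec n$. Consequently,
$$
\mathcal N_z\prec R^{d/2}\ \text{ for every }\rho,\qquad U(z)\prec R^d\langle z\rangle^{2-d}+R^{d/2}. \tag{6.5}
$$

*Step 4. A comparison function.* Take $\mu,\bar u,u$ from Section 5, in case (I), with $m=n$ and $o=0$. The function $\bar u$ is radially decreasing away from $0$, and $\bar u\asymp s^2$ outside $B_{R/2}$. For $\rho\ge R+d$, let
$$
u_\rho=nG_\rho(\cdot,0)-\sum_{y\in\mathcal C}G_\rho(\cdot,y)\mu(y),\qquad\delta_\rho(x)=1+\rho-|x|.
$$
We claim that on $\mathcal C\cap B_\rho$, for some $c>0$,
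$$
u_\rho-\bar u\prec\delta_\rho\ \text{ outside }B_{3R/4},\qquad u_\rho\ge cR^2\ \text{ in }B_{3R/4}\ \text{ w.o.p.} \tag{6.6}
$$

Let $v=u-\bar u-\chi\cdot D\bar u$. Outside $B_{R/2}$, the function $D\bar u$ has a bounded Lipschitz constant, so Proposition 5.3 gives $v\prec R$ and $\nabla v\prec1$ there. It follows that $v(x)-v(y)\prec\langle x-y\rangle$ for $x,y\notin B_{3R/4}$. Indeed, if $|x-y|$ is at most a small multiple of $R$, we sum along the path given by Proposition 4.1. Otherwise we use $v\prec R$.

Let $X_*$ be the exit point from $B_\rho$ of a walk started at $x$, and write $E_x$ for the expectation over this walk. Then $u_\rho(x)=u(x)-E_xu(X_*)$, and $u=v$ outside $B_\rho$. Hence
$$
u_\rho(x)-\bar u(x)=\chi(x)\cdot D\bar u(x)+E_x[v(x)-v(X_*)].
$$
The first part of (6.6) follows from $|D\bar u|\lesssim s$ and (A.1).

Since $u_\rho-u\prec R$, it suffices to prove the second part for $u$. Outside $B_{c_0R}$, for fixed $c_0$, it follows from Proposition 5.3. Inside, apply the minimum principle to the superharmonic function $u+P$. The oscillation of $P$ on $B_{c_0R+1}$ is at most $Cc_0^2R^2+O_\prec(R)$, so a small $c_0$ gives the claim.

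*Step 5. Iteration.* For $\gamma\in(0,1]$, consider the statement

$(\mathrm H_\gamma)$: $U\prec s^2+R^{2\gamma}$ outside $B_{R/2}$, and $|x|-R\prec R^\gamma$ for all $x\in A\,\triangle\,(\mathcal C\cap B_R)$.

By (6.5) and (6.3), $(\mathrm H_1)$ holds. It remains to show that $(\mathrm H_\gamma)$ implies $(\mathrm H_{\gamma/2})$.

Fix a small $\varepsilon>0$, and set $w=R^{\gamma+\varepsilon}$ and $\rho=R+2w$. W.o.p., $A\subset B_{R+w}$, and $\delta_\rho\le4w$ on $(\mathcal C\cap B_\rho)\setminus A$. Also $U\prec\delta_\rho^2$ on $A\setminus B_{R/2}$.

Let $z\in\mathcal C\cap B_\rho$ with $|z|\ge3R/4$. We use (A.3) with $\delta_\rho(y)\le\delta_\rho(z)+|y-z|$, and (6.5) for $y\in B_{R/2}$, to get
$$
\sum U\,\Gamma G_\rho(z,\cdot)\prec\sum_{|y|<\rho}\frac{\delta_\rho(z)^2}{\langle y-z\rangle^{2d-2}}+\sum_{|y|<R/2}\frac{R^d}{\langle y\rangle^{d-2}}\,\frac{\delta_\rho(z)^2}{R^{2d}}\prec\delta_\rho(z)^2.
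$$
Thus $\mathcal N_z\prec\delta_\rho(z)$.

Let $\Phi(z)=U(z)-\mathcal N_z-u_\rho(z)$. By (6.4), $\Phi$ vanishes outside $B_\rho$, and $L\Phi=\mu-\mathbf 1_A$ inside. We apply the maximum principle twice.

- On $A$, we have $L\Phi\le0$. Outside $A$, we have $\Phi(z)=-\mathcal N_z-u_\rho(z)$. By (6.5) and (6.6), this is negative in $B_{3R/4}$ and at most $O_\prec(w)$ elsewhere.
- On $\{\mu=1\}$, we have $L\Phi\ge0$. In the rest of $B_\rho$, we have $U\ge0$, $\bar u\lesssim1$ and $\delta_\rho\lesssim w$, so $\Phi\ge-O_\prec(w)$.

Therefore $\Phi\prec w$. It follows that $U>0$ on $\mathcal C\cap B_{3R/4}$ w.o.p., and that $U=\bar u+O_\prec(s+w)$ outside $B_{3R/4}$. With (6.5), this gives $U\prec s^2+w$ outside $B_{R/2}$. It also shows that $U(x)>0$, and hence $x\in A$, when $s(x)\ge R^\varepsilon\sqrt w$. Finally, (6.3) bounds the outer radius by $R+O_\prec(\sqrt w)$. Since $\varepsilon$ is arbitrary, $(\mathrm H_{\gamma/2})$ holds. ∎

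## 7. The contribution of the environment

Harmonic functions on $\mathcal C$ satisfy the mean value property on balls only approximately. We now compute the defect, under the unconditioned measure $\mathbb P$.

Let $\varphi$ and $\mu$ be as in Section 5, and let $H$ be a harmonic polynomial with $H(0)=0$. In case (I), we assume that $DH(0)=0$. In case (II), we assume that $H$ is linear. Write $H_R=H(\cdot/R)$.

Let $\Lambda=\mathbb Z^d\cap B_{4R}$, and let $V$ be the set of sites of $\Lambda$ joined to $\Lambda^c$ by an open path. Let $h$ be harmonic on $V$ and equal to $H_R$ elsewhere. Let $o$ be the point of $V$ closest to $0$, with ties broken by a fixed order. We set
$$
m=\sum_V\mu,\qquad X=\sum_{x\in V}\mu(x)\,(h(o)-h(x)),
$$
with $X=0$ if $V$ is empty. The variable $X$ depends on finitely many edges, and $|X|\lesssim R^d$.

**Theorem 7.1 (Defect in the mean value property).** *We have*
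$$
X=\sum_e\Big(J_\varphi(\tfrac eR)\cdot\xi_e\,DH(\tfrac eR)-(\varphi H)(\tfrac eR)\,\zeta_e\Big)+O_\prec\big(R^{(d-1)/2}\big). \tag{7.1}
$$
*Moreover, for every polynomial $g$,*
$$
\sum_x(\mathbf 1_{\mathcal C}(x)-\theta)\,\mu(x)\,g(\tfrac xR)=\sum_e(\varphi g)(\tfrac eR)\,\zeta_e+O_\prec\big(R^{(d-1)/2}\big). \tag{7.2}
$$

*Proof. Step 1. Expansion of the gradients.* By Proposition 4.1, $V\setminus\mathcal C$ lies within distance $O_\prec(1)$ of $\Lambda^c$. Also $|o|\prec1$ and $m-\bar m\prec R^{d/2}$. Let $u$ be as in Proposition 5.3, and let $\beta(e)=1+\operatorname{dist}(e,\partial B_{4R})$.

Let $h'$ be the approximation of $H_R$ on $B_{6R}$ given by Lemma 5.1. By the maximum principle, $h-h'\prec R^{-1}$ on $\mathcal C\cap\Lambda$. The maximum principle also applies on the small clusters that make up $V\setminus\mathcal C$. Hence $h-H_R\prec R^{-1}$ everywhere. Applying Proposition 5.2 to $h'$ and (4.2) to $h-h'$ gives
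$$
\nabla h(e)=R^{-1}DH(\tfrac eR)\cdot\nabla\Psi(e)+O_\prec\Big(\frac1{R\beta(e)}\Big). \tag{7.3}
$$

Let $u_\Lambda$ solve $Lu_\Lambda=m\mathbf 1_o-\mu$ on $V$ and vanish elsewhere. W.o.p. it vanishes on $V\setminus\mathcal C$. On $\mathcal C\cap\Lambda$, the difference $u_\Lambda-u$ is harmonic, with boundary values $\prec R$. So $u_\Lambda\prec R$ outside $B_{3R}$. By (5.3) and (4.2),
$$
\nabla u_\Lambda(e)=-RJ_\varphi(\tfrac eR)\cdot\nabla\Psi(e)+O_\prec\Big(\frac R{\beta(e)}+\frac{R^{d/2}}{\langle e\rangle^{d-1}}+\frac{\bar m}{\langle e\rangle^d}\Big). \tag{7.4}
$$

*Step 2. Changing one edge.* For $e$ touching $\Lambda$, set
$$
\mathrm{err}_e=\partial_eX-J_\varphi(\tfrac eR)\cdot Z_e\,DH(\tfrac eR)+(\varphi H)(\tfrac eR)\,\kappa_e.
$$
We compute $\partial_eX$ according to the number of endpoints of $e$ in $V^-\cup\Lambda^c$. If there is none, then $\partial_eX=0$.

If there are two, then $V$ and $o$ do not depend on $\omega_e$. On $V$ we have $L^-(h^+-h^-)=-\nabla h^+(e)(\mathbf 1_{\overline e}-\mathbf 1_{\underline e})$. Summation by parts gives
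$$
\partial_eX=\sum_V(L^-u_\Lambda^-)\,(h^+-h^-)=-\nabla u_\Lambda^-(e)\,\nabla h^+(e). \tag{7.5}
$$

If there is exactly one, say $x$, then opening $e$ attaches a finite cluster $K$. We have $h^+=h^-$ on $V^-$, and $h^+=h^+(x)$ on $K$. Thus
$$
\partial_eX=\big(h^+(o^+)-h^+(x)\big)\sum_K\mu+m^-\big(h^+(o^+)-h^+(o^-)\big). \tag{7.6}
$$

Fix $\varepsilon>0$. Call $e$ *exceptional* if it is within distance $R^\varepsilon$ of $\partial B_{4R}$ or of a discontinuity of $\varphi(\cdot/R)$. There are $O(R^{d-1+\varepsilon})$ such edges. For each of them, Step 1 and the two formulas above give $\mathrm{err}_e\prec1$.

For the other edges, w.o.p., an endpoint belongs to $V^-$ if and only if it belongs to $\mathcal C^-$, and $|K|=\kappa_e$ in (7.6). We claim that
$$
\mathrm{err}_e\prec\beta(e)^{-1}+R^{d-2}\langle e\rangle^{1-d}. \tag{7.7}
$$
In the situation of (7.5), we multiply (7.3) and (7.4), noting that $\beta\gtrsim R$ on the support of $J_\varphi(\cdot/R)$. The sizes of the factors are as follows.

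- In case (I), $\nabla h\prec\langle e\rangle/R^2$ and $R|J_\varphi(e/R)|\lesssim R^d\langle e\rangle^{1-d}$.
- In case (II), $\nabla h\prec1/R$, $|J_\varphi|\lesssim1$ and $\bar m=0$.

Both cases give (7.7).

In (7.6), the first term is $-(\varphi H)(e/R)\kappa_e+O_\prec(R^{-1})$. The second vanishes unless $o^+\in K$, which forces $|e|\prec1$. It is then $\prec R^{d-2}$, as we see by summing $\nabla h^+$ along a short path from $o^-$ to $o^+$. Indeed, near the origin, $m^-\nabla h^+\prec R^{d-2}$ in case (I), and $m^-\nabla h^+\prec R^{d/2-1}$ in case (II). This proves (7.7).

Since $d\le3$, we obtain, for every $q$,
$$
\sum_e\|\mathrm{err}_e\|_q^2\lesssim R^{2\varepsilon}\big(R^{d-1}+R^{2d-4}\big)\lesssim R^{d-1+2\varepsilon}.
$$
Proposition 3.1 and Markov's inequality now give (7.1) with $X-\mathbb EX$ in place of $X$.

The same argument applied to $\sum_V\mu\,g(\cdot/R)$ proves (7.2). Its derivative is $\sum_K\mu\,g(\cdot/R)$ in the situation of (7.6), and zero otherwise.

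*Step 3. The expectation.* It remains to show that $|\mathbb EX|\lesssim R^{d-2+\varepsilon}$. In case (II), $\sum_V\mu h$ has mean zero by the symmetry $x\mapsto-x$, and $mh(o)\prec R^{d/2-1}$. So we consider case (I).

For $x\in\mathcal C$, let $\chi_*(x)$ be $\chi(x)$ minus the average of $\chi$ over $\mathcal C\cap B(x,R)$. This field is stationary and equivariant under the symmetries of the lattice. It satisfies $\chi_*\prec1$ and $\nabla\chi_*-\nabla\chi\prec R^{-1}$. Put
$$
\Psi_*=x+\chi_*,\qquad\tilde h=H_R+\chi_*\cdot DH_R,\qquad\tilde u=\bar u+\chi_*\cdot D\bar u.
$$
Let $v=\eta\,(h-\tilde h)$, where $\eta$ equals $1$ on $B_{2R}$, vanishes outside $B_{3R}$, and satisfies $|D\eta|\lesssim1/R$. By (7.3) and (5.3), for $|e|\le4R$,
$$
\nabla v(e)\prec R^{-2},\qquad\nabla(u-\tilde u)(e)\prec R^d\langle e\rangle^{-d}.
$$
Let $\mathcal D(f,g)$ be the sum of $\nabla f\,\nabla g$ over the open edges of $\mathcal C$. Then $\mathcal D(u-\tilde u,v)\prec R^{d-2}$. Also $\mathcal D(\tilde u,h)=0$, since $\tilde u$ is supported in $B_R$, and $m\tilde h(o)\prec R^{d-2}$. W.o.p. we have $X=\sum_{\mathcal C}h\,Lu$. Therefore
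$$
X=\sum_{\mathcal C}\tilde h\,Lu+\mathcal D(u,v)=-\sum_{\mathcal C}\mu\tilde h-\mathcal D(\tilde u,\tilde h)+O_\prec(R^{d-2}). \tag{7.8}
$$
By symmetry, $\mathbb E[\mathbf 1_{\mathcal C}\chi_*]=0$. So $\sum_{\mathcal C}\mu\tilde h$ has expectation $\theta\sum\mu H_R=\theta\int_{B_R}H_R+O(R^{d-2})$, and the integral vanishes.

We turn to $\mathcal D(\tilde u,\tilde h)$. Let $y_e$ be the midpoint of $e$, and let $\hat\chi_e$ be the mean of $\chi_*$ over its endpoints. For $F\in\{\bar u,H_R\}$, Taylor's formula gives
$$
\nabla(F+\chi_*\cdot DF)(e)=DF(y_e)\cdot\nabla\Psi_*(e)+\hat\chi_e\cdot\nabla(DF)(e)+\mathrm{rem}_F(e).
$$
Here $\mathrm{rem}_{H_R}\prec R^{-3}$. We have $\mathrm{rem}_{\bar u}\prec1$ within distance $2$ of $\partial B_R$, and $\mathrm{rem}_{\bar u}\prec R^d\langle e\rangle^{-d-1}$ elsewhere. Moreover, $\nabla\tilde h\prec\langle e\rangle/R^2$ and $\nabla\tilde u\prec R^d\langle e\rangle^{1-d}$. So the remainders contribute $O_\prec(R^{d-2})$ to $\mathcal D(\tilde u,\tilde h)$. The terms quadratic in $\hat\chi_e$ obey the same bound.

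The point reflection through $y_e$ changes the sign of $\hat\chi_e$ and preserves $\nabla\Psi_*(e)$. Hence the terms linear in $\hat\chi_e$ have mean zero. What is left has expectation
$$
\sum_{i=1}^d\ \sum_{e\parallel\mathbf e_i}D\bar u(y_e)\cdot S_i\,DH_R(y_e),\qquad S_i=\mathbb E\big[\omega_e\mathbf 1_{\mathcal C}(\underline e)\,\nabla\Psi_*(e)\otimes\nabla\Psi_*(e)\big]\quad(e\parallel\mathbf e_i).
$$
In $B_R$, the function $D\bar u\otimes DH_R$ is $O(R^{d-2}|y|^{2-d})$, and its second derivatives are $O(R^{d-2}|y|^{-d})$. Near $\partial B_R$, its Lipschitz constant is $O(1/R)$. By the midpoint rule, the last sum equals $\int D\bar u\cdot(\sum_iS_i)DH_R+O(R^{d-2+\varepsilon})$. The matrix $\sum_iS_i$ is scalar by symmetry. Finally, $\int D\bar u\cdot DH_R=0$, because $H$ is harmonic and $\bar u$ has compact support. ∎

## 8. Proofs of the main results

We work under $\mathbb P_0$, so that $o=0$. Let $\mu_{r,c}(x)=|(x+\square)\cap B(c,r)|$ and $\mu_r=\mu_{r,0}$.

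Let $x_k$ be the first site outside $A_{k-1}\cap\Lambda$ visited by the $k$th walk, with $A_0=\emptyset$. For $h$ harmonic on $\mathcal C\cap\Lambda$, the process
$$
M_n(h)=\sum_{k\le n}\big(h(x_k)-h(0)\big)
$$
is a martingale given $\omega$. By Theorem 6.1, if $R\le r_n\le2R$, then w.o.p. $M_n(h)=\sum_{A_n}h-nh(0)$.

### Proof of Theorem 2.1

*Step 1. An expansion of $\mathcal E_n(f)$.* Take $R=r_n$. Let $h$ and $X$ be as in Section 7, in case (I), for the polynomial $H^\sharp$. We show that
$$
\mathcal E_n(f)=R^{-d/2}\Big[M_n(h)+\sum_e\Big(J(\tfrac eR)\cdot\xi_e\,DH^\sharp(\tfrac eR)-(\mathbf 1_BH)(\tfrac eR)\,\zeta_e\Big)\Big]+O_\prec(R^{-1/2}). \tag{8.1}
$$
In this step, $\simeq$ denotes equality up to $O_\prec(R^{(d-1)/2})$. Note that $R^{d-2}\le R^{(d-1)/2}$.

By Theorem 6.1 and (4.1), $c_n\prec1$. So the two domains in (2.1) differ only in a shell of width $\prec1$ around $\partial B_R$. In this shell, $f(y/R)=H(x/R)+O_\prec(1/R)$ for $y\in x+\square$. Hence
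$$
R^{d/2}\mathcal E_n(f)\simeq\sum_{\mathcal C}(\mathbf 1_{A_n}-\mu_{R,c_n})\,H_R. \tag{8.2}
$$

For a harmonic polynomial $g$, with $g_R=g(\cdot/R)$, we have
$$
\sum_{\mathcal C}\mu_{R,c_n}\,g_R\simeq n\,g(c_n/R)+\sum(\mathbf 1_{\mathcal C}-\theta)\,\mu_R\,g_R. \tag{8.3}
$$
Indeed, for $|c|\le R^\varepsilon$, the midpoint rule and the mean value property give $\theta\sum\mu_{R,c}\,g_R=n\,g(c/R)+O(R^{d-2})$. We then apply (4.1) to the weights $(\mu_{R,c}-\mu_R)g_R$, whose squared $\ell^2$ norm is $O(R^{d-1+\varepsilon})$. A union bound over a grid of mesh $R^{-d-1}$ allows us to take $c=c_n$.

Let $H^\flat=H-H^\sharp$. This function is affine, so $\sum_{A_n}H^\flat_R=nH^\flat(c_n/R)$. By (8.3), its contribution to (8.2) is
$$
\simeq-\sum(\mathbf 1_{\mathcal C}-\theta)\,\mu_RH^\flat_R.
$$

For $H^\sharp$, we have $nH^\sharp(c_n/R)\prec R^{d-2}$. Thus (8.3), which also holds with $0$ in place of $c_n$, lets us replace $\mu_{R,c_n}$ by $\mu_R$. The sum runs over a thin shell, so we may also replace $H^\sharp_R$ by $h$. The contribution of $H^\sharp$ is therefore
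$$
\simeq\sum_{\mathcal C}(\mathbf 1_{A_n}-\mu_R)\,h\simeq M_n(h)+X+(n-m)h(0)\simeq M_n(h)+X.
$$
Theorem 7.1 now gives (8.1).

*Step 2. Passage to the limit.* By linearity in $f$, it suffices to consider a finite sum $\sum_j\mathcal E_{n_j}(f_j)$, with $n_j=\lfloor t_j^dN\rfloor$. We apply (8.1) to each term.

The terms involving $M$ add up to a martingale with increments $O(N^{-1/2})$. By Theorem 6.1, (4.1) and the bound $h-H^\sharp_R\prec R^{-1}$, the sum of the squared increments converges in probability to
$$
v_1=\theta\int\Big(\sum_jt_j^{-d/2}(\mathbf 1_BH_j^\sharp)(y/t_j)\Big)^2dy.
$$
Every subsequence has a further subsequence along which this convergence holds in conditional probability for almost every $\omega$. By the martingale central limit theorem [21], the characteristic function of the martingale given $(\omega,\tau)$ converges in probability to that of a centred Gaussian variable of variance $v_1$.

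The sums over edges are functions of $(\omega,\tau)$. Their weights are rescalings of piecewise continuous functions bounded by $C|y|^{2-d}\mathbf 1_B(y)$, which is square integrable for $d\le3$. So Proposition 3.2 applies, and the limiting variance is that of the terms in $\Xi$ and $\Upsilon$ in (2.3). Conditioning on $(\omega,\tau)$ shows that the two Gaussian limits are independent. ∎

### Proof of Theorem 2.2

Normalize $\chi(0)=0$, and write
$$
c_n=b_n+\frac1n\sum_{A_n}\Psi,\qquad b_n=-\frac1n\sum_{A_n}\chi.
$$

*Step 1. The contribution of the walks.* Almost surely, $|\Psi(x)|\le C(\omega)\langle x\rangle$. In the $k$th term of $\sum_{A_n}\Psi$, stop the walk if it leaves $B_{2r_k}$. By Theorem 6.1, this changes only finitely many terms. Given $\omega$, the result is a martingale whose $k$th increment is $O(k^{1/d})$. The maximal Azuma inequality on dyadic blocks shows that, almost surely,
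$$
\frac1n\sum_{A_n}\Psi=O\big(n^{1/d-1/2}\sqrt{\log\log n}\big).
$$
This is negligible in both parts of the theorem.

*Step 2. Increments of $b_n$.* Let $R=r_N$, $N\le n\le2^dN$ and $t=r_n/R$. Let $h$ and $X$ be as in Section 7, in case (II), for $H(y)=y$, taken coordinate by coordinate. Write $-\chi=(x-Rh)+(Rh-\Psi)$. Both terms are $\prec1$, and the second is harmonic. Applying Theorem 6.1 to the first and Azuma's inequality to the second, we get
$$
b_n=Rh(0)+\frac1n\sum_{x\in\mathcal C}\mu_{r_n}(x)\,(x-Rh(x))+O_\prec(R^{-1}).
$$
Subtract the same formula for $n=N$. With $\mu=t^{-d}\mu_{r_n}-\mu_R$, this gives
$$
b_n-b_N=\frac RN\Big(\sum_{x\in\mathcal C}\mu(x)\frac xR+X-mh(0)\Big)+O_\prec(R^{-1}).
$$
We have $\sum_{\mathbb Z^d}\mu(x)x=0$ and $mh(0)\prec R^{d/2-1}$. When we insert (7.1) and (7.2), the terms in $\zeta_e$ cancel. By (5.2) and the symmetry of $\xi_e$,
$$
b_n-b_N=\Sigma(r_n)-\Sigma(r_N)+O_\prec(R^{-1/2}), \tag{8.4}
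$$
where $\Sigma(r)=0$ for $r\le1$, and otherwise
$$
\Sigma(r)=\frac1{d|B|\bar a}\sum_e\big((|e|\vee1)^{-d}-(|e|\vee r)^{-d}\big)\,\xi_e\,\underline e.
$$
Summing (8.4) along $N=2^{dj}$ and using the Borel–Cantelli lemma, we find that $b_n-\Sigma(r_n)$ converges almost surely.

*Step 3. Dimension two.* By (3.1), $\mathbb E|\Sigma(r)-\Sigma(r')|^4\lesssim\log^2(r/r')$ for $r,r'\ge1$. So the processes $s\mapsto\Sigma(N^{s/2})/\sqrt{\log N}$ are tight, by Kolmogorov's criterion.

Up to an error bounded in $L^2$,
$$
\Sigma(r)=\frac1{2\pi\bar a}\sum_{1\le|e|\le r}\frac{\xi_e\,\underline e}{|e|^2}.
$$
By (3.1), the covariance of $\Sigma_1(r)$ and $\Sigma_1(r')$ is asymptotic to
$$
\frac{\log(r\wedge r')}{4\pi^2\bar a^2}\int_{\partial B}\mathsf Q(\mathbf e_1\otimes y,0)\,dy=2\sigma^2\log(r\wedge r')
$$
when $r$ and $r'$ are fixed positive powers of $N$. By the symmetries of the lattice, the two coordinates are uncorrelated and have the same covariance. Proposition 3.2 then identifies the limit as $\sigma$ times a Brownian motion. Since $\log r_n=\frac12\log n+O(1)$, part (1) follows. The positivity of $\sigma$ comes from Proposition 4.5.

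*Step 4. Dimension three.* By (3.1), the right side of (8.4) is $\prec R^{-1/2}$, so $b_n$ converges almost surely. By Theorem 6.1, the limit is $-\lim n^{-1}\sum_{\mathcal C}\mu_{r_n}\chi$, which is a function of $\omega$.

Moving the origin to $x\in\mathcal C$ changes this function by $\chi(x)-\chi(0)$. If it were almost surely constant, then $\chi$ would be constant, and $x\mapsto x$ would be harmonic on $\mathcal C$. This fails at sites of degree one. ∎

### Proof of Corollary 2.3

Let $\lambda=\theta/(2\bar a)$, and set $T=\frac12(\Xi_{11}+\Xi_{22})$, $T'=\frac12(\Xi_{11}-\Xi_{22})$ and $T''=\Xi_{12}$. By the symmetries of the lattice, the noises $(\Upsilon,T)$, $T'$ and $T''$ are independent. Formula (2.3) becomes
$$
\mathscr E_1(z^k)=\int_B\Big(z^k(\sqrt\theta\,W-\Upsilon)+\lambda k(|z|^{-2}-1)z^k\,T+\lambda k(1-|z|^2)z^{k-2}(T'+iT'')\Big).
$$
Write $q(\cdot)$ and $q(\cdot,\cdot)$ for variances and covariances per unit volume. Then $q_*:=q(T)+q(T')+q(T'')=8\pi\bar a^2\sigma^2$. Integration in polar coordinates gives
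$$
\mathbb E|\mathscr E_1(z^k)|^2=\pi\,\frac{\theta+q(\Upsilon)-2\lambda\,q(\Upsilon,T)}{k+1}+\pi\lambda^2q_*\Big(\frac1{k-1}+\frac1{k+1}\Big).
$$
This is (1.1), with $\alpha=q(\Upsilon-\lambda T)+\lambda^2\big(q(T')+q(T'')\big)$. By Proposition 4.5, $\alpha>0$. ∎

## Appendix: The Green function of a ball

Recall that $\delta_\rho(x)=1+\rho-|x|$, and that $X_*$ is the exit point of the walk from $B_\rho$.

**Proposition A.1.** *Let $x,y\in\mathcal C\cap B_\rho$ and $\ell=\langle x-y\rangle$, and let $e$ be an open edge containing $y$. Then*
$$
E_x|X_*-x|\prec\delta_\rho(x), \tag{A.1}
$$
$$
G_\rho(x,y)\prec\ell^{2-d}\Big(1\wedge\frac{\delta_\rho(x)}\ell\Big)\Big(1\wedge\frac{\delta_\rho(y)}\ell\Big), \tag{A.2}
$$
$$
\nabla G_\rho(x,\cdot)(e)\prec\ell^{1-d}\Big(1\wedge\frac{\delta_\rho(x)}\ell\Big). \tag{A.3}
$$

*Proof.* Let $\pi_x(\lambda)$ be the probability that the walk from $x$ reaches distance $\lambda$ from $x$ no later than it exits $B_\rho$. We first show that
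$$
\pi_x(\lambda)\prec\delta_\rho(x)/\lambda. \tag{A.4}
$$
We may assume that $\lambda\ge4\delta_\rho(x)$. Choose a unit vector $\nu$ with $x=|x|\nu$, and let $x_0=(\rho+1)\nu$. For $z\in\mathbb R^d$, put $z'=(z-x_0)/(4\lambda)$ and $s=-z'\cdot\nu$. The polynomial
$$
H(z)=|z'|^2+d\,s(1-s)
$$
is harmonic, and $H(x)\lesssim\delta_\rho(x)/\lambda$.

Stop the walk when it exits $B_\rho$ or reaches distance $\lambda$ from $x$. Up to that time, $|z'|<1$ and $0\le s\le1$, so $H\ge|z'|^2$. If distance $\lambda$ is reached, then $|z'|\ge3/16$. Optional stopping, applied to the approximation of $H$ on $B(x_0,4\lambda)$ from Lemma 5.1, proves (A.4). Summing over dyadic $\lambda$ gives (A.1).

We have $G_\rho(x,y)=G(x,y)-E_xG(X_*,y)$. By (4.3), and since $G\ge0$ when $d=3$, this gives $G_\rho(x,y)\prec\ell^{2-d}$. For $\ell\ge8$, stop the walk from $x$ at distance $\ell/4$ and use (A.4). This produces the factor $1\wedge\delta_\rho(x)/\ell$. Repeating the argument in the variable $y$ proves (A.2).

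Finally, let $\lambda=(\delta_\rho(y)\wedge\ell)/8$. If $\lambda\ge2$, then $G_\rho(x,\cdot)$ is harmonic on $\mathcal C\cap B(e,\lambda)$, and (A.3) follows from (4.2) and (A.2). If $\lambda<2$, it follows from (A.2) alone. ∎
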